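\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\PP{\mathcal{P}}
\def\G{\mathcal{G}}
\def\LL{\mathcal{L}}
\def\EE{\mathcal{E}}
\def\BB{\mathcal{B}}
\def\CC{\mathcal{C}}
\def\L{\Lambda}
\def\ve{\varepsilon}

\begin{document}
\title{The order of the phase transition of fully-connected bond percolation in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fully-connected bond percolation is Bernoulli percolation on $\Z^d$ conditioned to have exactly one open cluster. Dereudre showed that it passes from the vacuum to an infinite cluster at a threshold $p^*(d)$, and left open what happens there. We prove that in high dimension the transition is continuous and that every stationary Gibbs measure has a density of order $p-p^*(d)$. More generally, we determine the order of the transition at every point of the critical curve of the model in which the cluster is weighted by its volume and its perimeter. The pressure vanishes with exponent $1$ on one side of the critical point of Bernoulli percolation, with exponent $3/2$ at that point, and with exponent $2$ on the other side. The percolation point is therefore the only tricritical point. The diagrams are controlled without the lace expansion, by a short argument based on the symmetries of $\Z^d$ and on additive combinatorics.
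\end{abstract}

{\it key words:} lattice animals, collapse transition, tricritical point, square diagram, additive energy.

\section{Introduction}

Fully-connected bond percolation was introduced by Dereudre \cite{D}. One takes Bernoulli bond percolation of parameter $p$ on $\Z^d$ and conditions the open edges to form a single cluster. Although no monotonicity in $p$ is available, he proved that a threshold $p^*(d)$ separates a vacuum phase from a phase with an infinite cluster. He left open the behaviour at $p^*(d)$, and raised the possibility of a liquid-gas transition, in which the vacuum coexists with a cluster of positive density.

The question is best asked for his two-parameter model, where a cluster with $N$ edges and $\partial N$ boundary edges has weight $e^{\lambda N+\mu\partial N}$. For each $\mu$ there is a threshold $\lambda^*(\mu)$. Let $p_c$ be the Bernoulli threshold and $\mu_c=\log(1-p_c)$. For $\mu<\mu_c$ coexistence does occur, since the infinite Bernoulli cluster is a Gibbs measure at $\lambda^*(\mu)$. The order of the transition was unknown for every $\mu>\mu_c$, and in particular for the fully-connected model, which is the case $\mu=0$.

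Our main result settles the question for all $\mu$ when $d$ is large. At $\lambda=\lambda^*(\mu)+\ve$ the density of every stationary Gibbs measure is
\begin{itemize}
\item of order $1$ if $\mu<\mu_c$ (first order transition),
\item of order $\sqrt\ve$ if $\mu=\mu_c$ (tricritical point),
\item of order $\ve$ if $\mu>\mu_c$ (second order transition).
\end{itemize}

One motivation comes from branched polymers. The same weights define a standard model of self-interacting lattice animals, and a positive density at $\lambda^*(\mu)$ is the signature of its collapsed phase. Simulations and field theory place the percolation point on the collapse line \cite{HG,JS}; see \cite{Ham,IJM} for related rigorous work. The difficulty is to exclude a dense phase on the whole subcritical side, arbitrarily close to the percolation point. This is what we do. Dense phases of polymers have been studied rigorously before, notably for the supercritical self-avoiding walk \cite{DKY}, with the emphasis on their geometry at a fixed supercritical fugacity.

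The closest earlier results concern a single finite cluster. Hara and Slade proved mean-field behaviour in high dimension for percolation \cite{HS1} and for unweighted animals \cite{HS2}, and Fitzner and van der Hofstad \cite{FH} brought the latter down to $d\ge17$. These works use the lace expansion. They correspond to the points $\mu=\mu_c$ and $\mu=0$ of the critical curve. We need the whole curve, so we give a direct argument. Like the approach of Duminil-Copin, Markar, Panis and Slade \cite{DMPS} to spread-out and weakly coupled models, it rests on an upper and a lower differential inequality. Other methods avoiding the lace expansion appear in \cite{DP,BR}. The new ingredient here is a smoothing inequality for symmetric measures on $\Z^d$.

We do not obtain continuity in low dimension. The dimension $d_0$ of our main theorem is an absolute constant, but it is very large and we have not computed it. For the fully-connected model, continuity holds for all $d\ge17$, and the lower bound on the density holds for all $d\ge3$. We do not address uniqueness of the Gibbs measure.

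Section \ref{S2} recalls the model, states the results and outlines the method. The estimates on the two-parameter model are in Section \ref{S3}, and the theorems are deduced from them in Section \ref{S4}.

\section{The fully connected bond percolation model}\label{S2}

\subsection{Description of the model}

Let $\L_n=\{-n,\dots,n\}^d$ and let $\EE_n$ be its set of edges. For a configuration on $\EE_n$, let $N$ be the number of open edges and $\partial N$ the number of closed edges touching an open one. Given a boundary condition, the two-parameter model gives weight $e^{\lambda N+\mu\partial N}$ to configurations with exactly one open cluster, and weight $0$ to the others. Its partition function is $Z_n^{\rm bc}(\lambda,\mu)$.

As in \cite{D}, $\LL_s(\lambda,\mu)$ is the set of stationary accumulation points of these measures, and $\G_s(\lambda,\mu)$ is the set of stationary solutions of the DLR equations that have exactly one cluster almost surely. The fully-connected model is obtained for $\lambda=\log(p/(1-p))$ and $\mu=0$; we then write $\LL_s(p)$ and $\G_s(p)$. The vacuum is denoted by $\delta_0$. The \emph{density} $\rho(P)$ of a stationary measure $P$ is the probability that an edge is open, averaged over the $d$ directions.

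We use the following facts from \cite[Section 3]{D}.
\begin{itemize}
\item[(F1)] The pressure $\PP(\lambda,\mu)=\lim_n \log Z_n^{\rm bc}(\lambda,\mu)/\#\EE_n$ exists, and is non-negative, convex and non-decreasing in $\lambda$. The limit is the same, and the convergence is uniform, over all boundary conditions and all boundary configurations whose unique cluster meets $\L_n$.
\item[(F2)] The threshold $\lambda^*(\mu)=\sup\{\lambda:\PP(\lambda,\mu)=0\}$ is finite, and $\G_s(\lambda,\mu)$ is empty below it and non-empty above it. The set $\LL_s(\lambda,\mu)$ is never empty, and it equals $\{\delta_0\}$ whenever $\G_s(\lambda,\mu)=\emptyset$.
\item[(F3)] At $(\lambda,\mu)=(\log r,\log(1-r))$ one has $Z_n^{\rm wired}=1$, and the wired measure is the law of the clusters meeting the boundary under Bernoulli percolation $\P_r$. For $\mu\le\mu_c$ one has $\lambda^*(\mu)=\log(1-e^\mu)$. For $\mu<\mu_c$, the law of the infinite cluster of $\P_{1-e^\mu}$ belongs to $\G_s(\lambda^*(\mu),\mu)$.
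\end{itemize}

\subsection{Results}

We write $a\asymp b$ if $a/b$ lies between two positive constants depending only on $d$ and $\mu$. The first theorem rules out a liquid-gas transition and gives the critical exponent of the density.

\begin{theo}\label{T1}
For $d\ge17$, $\G_s(p^*)=\emptyset$ and $\LL_s(p^*)=\{\delta_0\}$. Moreover there is $d_0$ such that, for $d\ge d_0$,
$$\rho(P)\asymp p-p^*\qquad\text{for all }p\in(p^*,1)\text{ and }P\in\G_s(p).$$
\end{theo}

Our main theorem describes the entire critical curve.

\begin{theo}\label{T2}
There is $d_0$ such that the following holds for all $d\ge d_0$ and all $\mu\in\R$. Let $\kappa=1$ if $\mu<\mu_c$, $\kappa=3/2$ if $\mu=\mu_c$, and $\kappa=2$ if $\mu>\mu_c$. For $\ve\in(0,1]$ and $P\in\G_s(\lambda^*(\mu)+\ve,\mu)$,
$$\PP(\lambda^*(\mu)+\ve,\mu)\asymp\ve^{\kappa}\qquad\text{and}\qquad\rho(P)\asymp\ve^{\kappa-1}.$$
The set $\G_s(\lambda^*(\mu),\mu)$ is non-empty if and only if $\mu<\mu_c$.
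\end{theo}

Part of this picture is valid in low dimension as well. An \emph{animal} $A$ is a finite connected subgraph of $\Z^d$, possibly a single vertex. It has $|A|$ edges and $V(A)$ vertices, and $\partial A$ is the set of edges outside $A$ with an endpoint in $A$.

\begin{theo}\label{T3}
Let $d\ge3$ and $\mu>\mu_c$. There is $c>0$ such that, for $\ve\in(0,1]$ and $P\in\G_s(\lambda^*(\mu)+\ve,\mu)$,
$$\PP(\lambda^*(\mu)+\ve,\mu)\ge c\ve^2\qquad\text{and}\qquad\rho(P)\ge c\ve.$$
If $\sum_{A\ni0}e^{\lambda^*(\mu)|A|+\mu|\partial A|}<\infty$, then $\G_s(\lambda^*(\mu),\mu)=\emptyset$.
\end{theo}

The exponents predicted by Parisi and Sourlas \cite{PS} make this series diverge for $d\le4$, so continuity there needs a different idea.

\subsection{Main tools and ideas}

To bound the pressure from above we cut the cluster into pieces of size about $m=1/\ve$. A functional BK inequality compares the pieces with an ideal gas of finite critical animals. In the mean-field regime the activity of this gas is $m^{-3/2}$ per site, which is enough for continuity. Each cut can moreover be made in about $\sqrt m$ ways, and this improves the bound to $m^{-2}=\ve^2$. For the lower bound we insert large animals one by one and separate them from the existing cluster by a local surgery.

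The mean-field estimates follow once a diagram of the two-point function $\tau$ is bounded. Let $\chi=\sum_z\tau(z)$ and $T_k=\int|\hat\tau|^k$. The classical differential inequalities \cite{AN,BFG,HT} give
$$\frac{dT_k}{d\chi}\le K\frac{T_{k+1}}{\chi^2},$$
where $K$ does not depend on $d$. With the trivial bound $T_{k+1}\le\chi T_k$ this is useless. However, a set that is invariant under the symmetries of $\Z^d$ has small additive energy when $d$ is large, and this gains a factor tending to $0$ in the trivial bound. Then $T_{10}$ grows at most like $\sqrt\chi$, and $T_8$ stays bounded. In passing, this gives a short new proof of the triangle condition of \cite{HS1} for large $d$.

\section{The two-parameter model}\label{S3}

\subsection{Animals and the splitting inequality}

Put $x=e^\lambda$, $y=e^\mu$ and
$$q=\max(1-y,0),\qquad s=\max(y,1),\qquad t=xs^{2d-2},\qquad w(A)=s^{-2d}x^{|A|}y^{|\partial A|}.$$
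We write $w_x$ when $x$ varies at fixed $\mu$. The total weight of a family $\mathcal F$ is $w(\mathcal F)$, and $w[f]=\sum_Aw(A)f(A)$. The symbol $\sum_{[A]}$ denotes a sum over animals up to translation, and $d_A$ is the graph distance in $A$. Since $|\partial A|\le2d+(2d-2)|A|$, we have $w(A)\le t^{|A|}$. If $y<1$ and $\CC_v$ is the open cluster of $v$, then
\begin{equation}\label{tilt}
w(A)=(x/q)^{|A|}\,\P_q(\CC_v=A)\qquad\text{for every }v\in A.
\end{equation}
The condition $\mu>\mu_c$ means $q<p_c$. With free boundary condition, (F1) gives
\begin{equation}\label{press}
\PP(\lambda,\mu)=\lim_{n\to\infty}\frac1{\#\EE_n}\log\sum_{A\subset\L_n}w(A),
\end{equation}
because the edges leaving $\L_n$ only contribute a factor $e^{O(n^{d-1})}$.

Until the end of Section \ref{Supper} we assume that $x\ge q$ and that $\P_q$ has no infinite cluster. A \emph{splitting} of $A$ is a sequence of edge-disjoint animals with union $A$. Any edge-disjoint subanimals of $A$ can be enlarged into a splitting, by distributing the remaining edges one at a time. For a function $f\ge0$ on animals, let
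$$f^*(A)=\max_{B\subset A}f(B)(q/x)^{|A|-|B|},\qquad\text{with }0^0=1.$$
The next lemma is a form of the functional BK inequality \cite{BK,GR}.

\begin{lemm}\label{Lsplit}
Let $f_1,\dots,f_k\ge0$, where $f_i$ vanishes on animals not containing a given vertex $v_i$. Then, with a maximum over splittings $(A_1,\dots,A_k)$ of $A$,
$$\sum_Aw(A)\max\prod_{i=1}^kf_i(A_i)\le\prod_{i=1}^kw[f_i^*].$$
\end{lemm}

\begin{proof}
Let $y\ge1$. If $A'$ and $A''$ are edge-disjoint and share a vertex, both touch the $2d$ edges at this vertex. Hence $|\partial(A'\cup A'')|\le|\partial A'|+|\partial A''|-2d$, and $w(A'\cup A'')\le w(A')w(A'')$. The claim follows by induction and summation.

Let $y<1$. Let $F_i(\omega)$ be the maximum of $f_i(B)(x/q)^{|B|}$ over the animals $B$ open in $\omega$. By \eqref{tilt}, $E_qF_i=w[f_i^*]$, and the left side is at most $E_q\max\prod_iF_i(\omega_i)$, where the $\omega_i$ range over disjoint sets of open edges. By monotone convergence we may work in a finite box.

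Replace the edges, one after the other, by $k$ independent copies, the $i$th copy being reserved for $F_i$. Fix everything except the current edge. Let $M_0$ be the maximum when this edge is unusable, and $M_i\ge M_0$ the maximum when only $F_i$ may use it. Say that $M_1$ is the largest. Before the replacement the conditional mean is $(1-q)M_0+qM_1$. Afterwards the maximum is at least $M_1$ if the first copy is open, and at least $M_0$ otherwise. So the mean does not decrease, and at the end it equals $\prod_iE_qF_i$.
\end{proof}

Two cases occur repeatedly. If $f$ is the indicator of a family closed under enlargement, possibly multiplied by $(x'/x)^{|A|}$ with $x'\ge q$, then $f^*=f$. If $f$ is the indicator of a single animal $R$, then $w[f^*]\le t^{|R|}$; in particular a single edge costs at most $t$.

Let $V_\ell(A)=\#\{z:d_A(0,z)\le\ell\}$ and define
$$\tau(z)=w\{A\ni0,z\},\quad g=\tau(0),\quad\chi=\sum_z\tau(z),\quad\sigma=\tau*\tau,\quad\beta(\ell)=\sum_{A\ni0}V_\ell(A)w(A).$$
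We have $g\ge1$, by \eqref{tilt} if $y<1$ and thanks to the one-vertex animal otherwise. Let $x_c<\infty$ be the common radius of convergence in $x$ of $g$ and $\chi$. For $\mu>\mu_c$ we have $x_c>q$, since the size of a subcritical cluster has an exponential tail \cite{AB,AN}.

We need the following tree-graph bounds:
\begin{equation}\label{tree}
\sum_{A\ni0,v}w(A)\le\sigma(v),\quad\sum_{A\ni0,v}V(A)w(A)\le\chi\sigma(v),\quad\sum_{A\ni0,v}V_\ell(A)w(A)\le\beta(\ell)\sigma(v).
\end{equation}
The first one follows from $g\ge1$. For the third, take a geodesic of $A$ from $0$ to $z$, of length at most $\ell$, and a shortest path from $v$ to this geodesic, ending at $u$. Lemma \ref{Lsplit} gives the bound $\sum_u\tau(u)\tau(v-u)\,w\{B:d_B(u,z)\le\ell\}$, and we sum over $z$. The second bound is the case $\ell=\infty$.

\subsection{Gluing inequalities}

Let $D$ be the uniform law on the $2d$ neighbours of $0$. For $x<x_c$ put
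$$T_k=\int_{[-\pi,\pi]^d}|\hat\tau(\xi)|^k\frac{d\xi}{(2\pi)^d},\qquad\Delta=\frac{50\,T_8}{\sqrt{2d}}.$$
For even $k$, $T_k=\tau^{*k}(0)$. For all $k\ge1$, $1\le g\le T_k^{1/k}\le\chi$. Let ${\rm br}_A(z)$ be the number of edges whose removal separates $0$ from $z$ in $A$.

\begin{lemm}\label{Lglue}
Assume that $x<x_c$ and $2dt\le3$. Then
\begin{align}
1&\ge2dt\,(g-\Delta),\label{G1}\\
\sum_z\sum_{A\ni0,z}{\rm br}_A(z)w(A)&\ge2dt\,(1-\Delta)\chi^2,\label{G2}\\
(2\ell+1)\beta(2\ell+1)&\ge2dt\,(1-\Delta)\beta(\ell)^2,\label{G3}\\
\sum_{A\ni0}|A|V(A)w(A)&\ge(2dt)^2(1-3\Delta)\chi^3.\label{G4}
\end{align}
\end{lemm}

\begin{proof}
Let $u$ be a neighbour of $0$. Say that $A\ni0$ and $B\ni u$ \emph{fit} if they have no common vertex and $\{0,u\}$ is the only edge of $\Z^d$ between them. Adding this edge then produces an animal with $|\partial A|+|\partial B|-2$ boundary edges, whose weight is at least $t\,w(A)w(B)$.

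We first bound the pairs that do not fit. Count each of $A$ and $B$ with multiplicity $1$, $V$ or $V_\ell$, distances being measured from $0$ in $A$ and from $u$ in $B$. Let $a,a'\in\{1,\chi,\beta(\ell)\}$ be the corresponding constants in \eqref{tree}. If the pair does not fit, there is a common vertex, or there are neighbours $v\in A$ and $v'\in B$ with $v\ne0$ or $v'\ne u$. Averaged over $u$, the weight of such pairs is thus at most
\begin{equation}\label{err}
aa'\Big[(D*\sigma*\sigma)(0)+4d\,(D*D*\sigma^\circ*\sigma)(0)\Big],\qquad\text{where }\sigma^\circ=\sigma\mathbf 1_{\Z^d\setminus\{0\}}.
\end{equation}
For $v\ne0$, splitting at the first edge of a path from $0$ to $v$ gives $\tau(v)\le2dtg\,(D*\tau)(v)$. Hence $\sigma^\circ\le4dtg\,D*\sigma\le6g\,D*\sigma$. By the Cauchy--Schwarz inequality,
$$(D^{*j}*\sigma*\sigma)(0)\le\big(D^{*2j}(0)\,T_8\big)^{1/2}.$$
Also $D^{*4}(0)\le D^{*2}(0)=(2d)^{-1}$ and $D^{*6}(0)\le15(2d)^{-3}$. The bracket in \eqref{err} is therefore at most $(1+12\sqrt{15}\,g)(T_8/2d)^{1/2}\le\Delta$.

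Now glue fitting pairs and sum over $u$. For \eqref{G1}, mark a vertex $z$ of $A$. Up to translation, the glued animal with its marks $u,z$ determines the added edge, which is the first edge of any path from $u$ to $z$. So $\chi\ge2dt(g\chi-\Delta\chi)$.

For \eqref{G2}, mark one vertex in $A$ and one in $B$. The added edge is one of those separating the two marks. For \eqref{G3}, take the marks within distance $\ell$ of $0$ and of $u$ respectively. They end up at distance at most $2\ell+1$, so at most $2\ell+1$ edges separate them.

For \eqref{G4}, take $A\ni0$, $B\ni u$ and $B'\ni u'$, with $u,u'$ neighbours of $0$ and one marked vertex in each animal. We ask that $A$ fit with $B$ and with $B'$, and that $B$ and $B'$ be at distance at least $2$. Averaged over $u,u'$, the pairs $(B,B')$ violating the last condition have weight at most
$$\chi^2\big[(D^{*2}*\sigma*\sigma)(0)+2d\,(D^{*3}*\sigma*\sigma)(0)\big]\le\chi^2\Delta.$$
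The glued animals thus have total weight at least $(2dt)^2(1-3\Delta)\chi^3$. In any tree joining the three marks, $0$ is the branch point, and $u,u'$ are the next vertices towards the second and third marks. So the gluing is injective up to translation. The three marks are distinct, and $(V-1)(V-2)\le|A|V$.
\end{proof}

\subsection{Smoothing by symmetry}

A set or a measure on $\Z^d$ is called \emph{symmetric} if it is invariant under permutations and sign changes of the coordinates. The additive energy $E(S)$ of a finite set $S$ is the number of solutions of $z_1+z_2=z_3+z_4$ in $S$. We use two classical results, both proved in \cite{TV}.
\begin{itemize}
\item (Balog--Szemer\'edi--Gowers) For $\eta>0$ there is $J=J(\eta)$ such that any finite subset $S$ of an abelian group with $E(S)\ge\eta(\#S)^3$ contains a set $S'$ with $\#S'\ge\#S/J$ and $\#(S'+S')\le J\#S'$.
\item (Freiman's lemma) If a finite set $S'\subset\R^d$ has affine dimension $k$, then $\#(S'+S')\ge(k+1)\#S'-k(k+1)/2$.
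\end{itemize}

\begin{lemm}\label{Lsmooth}
There is a sequence $\eta_d\to0$ such that every symmetric probability measure $\nu$ on $\Z^d$ satisfies
$$\nu^{*4}(0)\le\big(\eta_d+\nu(0)^3\big)\|\nu\|_\infty.$$
\end{lemm}

\begin{proof}
Fix $\delta\in(0,1)$. We claim that, for $d$ large in terms of $\delta$, every finite symmetric set $S\not\subset\{0\}$ satisfies $E(S)\le\delta^4(\#S)^3$.

Otherwise take $S'$ as above, with $J=J(\delta^4)$. Its dimension $k$ satisfies $\#S'\ge k+1$, so Freiman's lemma gives $k\le2J$. Thus $S'$ lies in a linear subspace $H$ of dimension at most $2J+1$. Let $z\ne0$ and let $Z$ be uniform on the orbit of $z$. The covariance of $Z$ is $|z|^2/d$ times the identity, so its projection on $H$ has mean square $|z|^2\dim H/d$. Hence $Z\in H$ with probability at most $\dim H/d$. As $\#S\ge2d$, we obtain
$$\#S/J\le\#(S\cap H)\le1+(2J+1)\#S/d\le(2J+2)\#S/d,$$
which is false for large $d$. This proves the claim.

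Now take $S=\{\nu>\delta\|\nu\|_\infty\}$, so that $\#S\le(\delta\|\nu\|_\infty)^{-1}$. Write $\nu^{*4}(0)$ as a sum over quadruples with sum zero. Those having an entry outside $S$ contribute at most $4\delta\|\nu\|_\infty$. The others contribute $\nu(0)^4$ if $S=\{0\}$, and at most $\|\nu\|_\infty^4E(S)\le\delta\|\nu\|_\infty$ if not. Since $\delta$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemm}\label{LT}
There is a sequence $\gamma_d\to0$ such that $T_{11}\le(\gamma_d\chi+g)\,T_{10}$ whenever $x<x_c$.
\end{lemm}

\begin{proof}
The measure $\nu=\tau^{*10}/\chi^{10}$ is symmetric and $\hat\nu\ge0$, so $\|\nu\|_\infty=\nu(0)=T_{10}/\chi^{10}$. Lemma \ref{Lsmooth} gives $T_{40}\le(\eta_d\chi^{30}+T_{10}^3)T_{10}$. By H\"older's inequality,
$$T_{11}\le T_{10}^{29/30}T_{40}^{1/30}\le\big(\eta_d^{1/30}\chi+T_{10}^{1/10}\big)T_{10}.$$
By symmetry $\tau(z)\le\chi/2d$ for $z\ne0$. Hence $\int|\hat\tau-g|^{10}\le\chi^8\sum_{z\ne0}\tau(z)^2\le\chi^{10}/2d$, and $T_{10}^{1/10}\le g+(2d)^{-1/10}\chi$.
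\end{proof}

\subsection{Bounding the diagrams}

Let $t_0=1/(8ed)$ and let $x_0$ be the value of $x$ for which $t=t_0$. At most $(4ed)^n$ animals with $n$ edges contain $0$. So $x_c>x_0$, and $\chi\le\sum_n(n+1)2^{-n}=4$ when $t=t_0$.

\begin{prop}\label{Psquare}
There are absolute constants $d_0$ and $M$ such that, for $d\ge d_0$, $\mu>\mu_c$ and $\max(q,x_0)\le x<x_c$,
$$T_8\le M,\qquad\Delta\le\frac16,\qquad2dtg\le2,\qquad x\,\partial_x\chi\ge\frac{\chi^3}{32e^2}.$$
\end{prop}

\begin{proof}
We follow a path in the plane $(x,y)$. If $q\le t_0$, we start from $(x_0,y)$ and increase $x$. If $q>t_0$, we first follow the percolation line $x+y=1$ from $(t_0,1-t_0)$ to $(q,1-q)$, and then increase $x$ at fixed $y$. In both cases $\chi\le4$ at the start and $2dt\ge1/(4e)$ throughout. The series converge locally uniformly at an exponential rate, so all quantities are continuous and piecewise differentiable. A prime denotes the derivative in $\log x$ along the path.

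Consider an initial segment of the path on which
\begin{equation}\label{boot}
\Delta\le1/6\qquad\text{and}\qquad2dt\le3.
\end{equation}
By \eqref{G1}, $2dtg\le2$ on this segment, and hence $g\le8e\le22$.

On the percolation line, Russo's formula gives $\tau'(z)=\sum_{A\ni0,z}{\rm br}_A(z)w(A)$. So $\tau'\le2dt\,D*\sigma$ by Lemma \ref{Lsplit}, and $\chi'\ge dt\chi^2$ by \eqref{G2}.

At fixed $y$ we have $\tau'(z)=\sum_b w\{A\ni0,z,b\}$, where $b$ ranges over the edges. The terms in which $b$ separates $0$ from $z$ contribute at most $2dt\,(D*\sigma)(z)$. In the other terms, $0$, $z$ and an endpoint $u$ of $b$ are connected in $A\setminus b$. Then $A$ splits into the edge $b$, an animal containing its other endpoint, and three animals joining some vertex to $0$, $z$ and $u$. Lemma \ref{Lsplit} yields
$$\tau'\le2dt\,(D*\sigma+g\chi\,\sigma).$$
Moreover \eqref{G4} gives $\chi'\ge\chi^3/(32e^2)$.

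For even $k$ we have $T_k'=k(\tau'*\tau^{*(k-1)})(0)$. Both $\tau^{*(k+1)}(0)$ and $(D*\tau^{*(k+1)})(0)$ are at most $T_{k+1}$. So $T_k'\le2dt\,kT_{k+1}$ on the percolation line, and $T_k'\le4k\chi T_{k+1}$ at fixed $y$. In both cases $\chi$ is increasing and
\begin{equation}\label{flow}
\frac{dT_k}{d\chi}\le K\frac{T_{k+1}}{\chi^2}\qquad\text{for }k\in\{8,10\},\quad\text{with }K=10^4.
\end{equation}
Take $d$ so large that $K\gamma_d\le1/2$. By Lemma \ref{LT},
$$\frac{d\log T_{10}}{d\chi}\le\frac1{2\chi}+\frac{22K}{\chi^2},\qquad\text{whence}\qquad T_{10}\le M_1\sqrt\chi,\quad M_1=4^{10}e^{22K}.$$
Since $T_9\le T_{10}^{9/10}\le T_{10}$, a second use of \eqref{flow} gives
$$T_8\le4^8+KM_1\int_1^\infty u^{-3/2}du=:M.$$

Choose $d_0$ such that also $50M/\sqrt{2d_0}\le1/12$. Then \eqref{boot} holds at the start, and on any initial segment it implies the stronger bounds $\Delta\le1/12$ and $2dt\le2$. By continuity it holds along the whole path.
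\end{proof}

\subsection{Critical animals}

From now on, the constants $c,C>0$ may depend on $d$ and $\mu$, and may change from line to line. Call an animal \emph{$\ell$-long} if it contains a self-avoiding path of length $3\ell$. The two recursions below are adapted from Kozma and Nachmias \cite{KN}.

\begin{lemm}\label{Lcrit}
Let $d\ge d_0$, $\mu>\mu_c$ and $x=x_c$. For every integer $\ell\ge1$,
$$\beta(\ell)\le C\ell\qquad\text{and}\qquad\sum_{[A]\ \ell\text{-long}}w(A)\le C\ell^{-3}.$$
\end{lemm}

\begin{proof}
First let $\max(q,x_0)\le x<x_c$ and put $\bar\beta(\ell)=\beta(\ell)/(\ell+1)$. By \eqref{G3} and Proposition \ref{Psquare}, $\bar\beta(2\ell+1)\ge\bar\beta(\ell)^2/64$. If $\bar\beta(\ell)>64$ for some $\ell$, iteration shows that $\beta$ is unbounded, whereas $\beta\le\chi<\infty$. So $\beta(\ell)\le64(\ell+1)$, and this passes to the limit $x\uparrow x_c$. So does the bound $g\le22$.

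Integrating the last inequality of Proposition \ref{Psquare} gives $\chi(x_ce^{-1/m})\le C\sqrt m$ for all large $m$. Since $|A|\le dV(A)$, a sum over dyadic ranges of $|A|$ then shows that, at $x=x_c$,
$$w\{A\ni0:|A|\ge m\}\le C/\sqrt m.$$

Let $\alpha(\ell)\le22$ be the critical weight of the animals containing a self-avoiding path of length $\ell$ starting at $0$. Suppose that $A$ contains such a path of length $2\ell$ and that $|A|\le m$. For each of the first $\ell$ vertices $u$ of the path, $A$ splits into an animal $A_1\ni0,u$ and an animal containing a self-avoiding path of length $\ell$ starting at $u$. We apply Lemma \ref{Lsplit} with the factor $e^{1-|A_1|/m}\ge1$ on the first piece, and sum over $u$. For large $m$ this gives
$$\alpha(2\ell)\le\frac C{\sqrt m}+\frac{C\sqrt m}\ell\,\alpha(\ell).$$
With $\sqrt m=\ell/(4C)$ we get $2\ell\alpha(2\ell)\le8C^2+\ell\alpha(\ell)/2$ for large $\ell$. As $\alpha$ is non-increasing, $\alpha(\ell)\le C/\ell$.

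An $\ell$-long animal has at least $\ell$ vertices from which two edge-disjoint self-avoiding paths of length $\ell$ start. Translating such a vertex to $0$ and using Lemma \ref{Lsplit}, we find $\ell\sum_{[A]\ \ell\text{-long}}w(A)\le\alpha(\ell)^2$.
\end{proof}

\subsection{Upper bounds for the pressure}\label{Supper}

The first bound holds in every dimension.

\begin{prop}\label{Pcrude}
Assume that $x\ge q$ and that $\P_q$ has no infinite cluster. For every integer $m\ge1$,
$$\PP\Big(\log x+\frac1m,\mu\Big)\le\frac{e^{2d+1}}m\,w_x\{A\ni0:|A|\ge m\}.$$
In particular, if $g(x)<\infty$ then $\PP(\log x+\ve,\mu)=o(\ve)$ as $\ve\downarrow0$.
\end{prop}

\begin{proof}
Let $|A|\ge m$. Take a rooted spanning tree of $A$, and attach each remaining edge to one of its endpoints as a pendant edge. Choose a lowest vertex with at least $m$ edges below it, and remove these edges; there are at most $2dm$ of them. Repeat while possible, and add what is left to the last piece. This splits $A$ into some number $k$ of animals, each with between $m$ and $(2d+1)m$ edges.

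There are at least $m^k$ ways to choose one edge in each piece, and $e^{|A|/m}\le e^{(2d+1)k}$. Hence, for $A\subset\L_n$,
$$e^{|A|/m}\le\sum_{S\subset\EE_n}\Big(\frac{e^{2d+1}}m\Big)^{\#S}\mathbf 1\{A\text{ splits into animals }B_b\ni b,\ b\in S,\text{ with }|B_b|\ge m\}.$$
Multiply by $w_x(A)$ and sum over $A$. By Lemma \ref{Lsplit} the result is at most
$$\Big(1+\frac{e^{2d+1}}m\,w_x\{A\ni0:|A|\ge m\}\Big)^{\#\EE_n}.$$
Animals with fewer than $m$ edges contribute $O(n^d)$, and \eqref{press} concludes.
\end{proof}

The sharp bound also exploits the freedom in the position of the cuts.

\begin{prop}\label{Pupper}
Let $d\ge d_0$ and $\mu>\mu_c$. Then $\PP(\log x_c+\ve,\mu)\le C\ve^2$ for $\ve\in(0,1]$.
\end{prop}

\begin{proof}
We may assume that $\ve$ is small. Here $w=w_{x_c}$. Let $\ell\ge1$, and let $\BB$ be the family of $\ell$-long animals of diameter at most $12\ell$ for their own graph distance.

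\emph{Step 1: a random splitting.} Given $A\subset\L_n$, fix a rooted spanning tree. Assign each tree edge to its endpoint farther from the root, and each other edge of $A$ to one of its endpoints. As long as the tree has height at least $6\ell$, do the following.

Select a deepest vertex by a fixed rule. Let $u$ be its ancestor $j$ generations up, with $j$ uniform in $\{3\ell,\dots,6\ell-1\}$. Remove the strict descendants of $u$ from the tree. The edges assigned to them form an animal $B\in\BB$. Mark a uniform edge $b$ of $B$ and record the pair $(b,|B|)$.

At the end there remains an animal $R$ of radius at most $6\ell$. There are $O(n^d)$ possibilities for $R$, the constant depending on $\ell$.

For a given $A$, the unordered record $\{(b_i,m_i)\}$ determines the whole run. Indeed, suppose that two runs with the same record agree up to some step, and then remove $B\subset B'$ with marks $b$ and $b'$. In the second run $b'$ is the only marked edge in $B'$, so $b=b'$. The recorded sizes then agree, and $B=B'$. Each record therefore has probability at most $\prod_i(3\ell m_i)^{-1}$.

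\emph{Step 2: comparison with an ideal gas.} Let $f_{b,m}$ be the indicator of $\{B\in\BB:b\in B,\ |B|=m\}$. For each $A$ the probabilities of the records add up to $1$. We insert this sum, and apply Lemma \ref{Lsplit} for each record and each $R$. This gives
$$\sum_{A\subset\L_n}w(A)e^{\ve|A|}\le O(n^d)\exp\Big(\sum_{b\in\EE_n}\sum_{m\ge1}\frac{e^{\ve m}}{3\ell m}\,w[f_{b,m}^*]\Big).$$
By translation invariance,
$$\sum_{b\in\EE_n}w[f^*_{b,m}]\le\#\L_n\sum_{[A]}w(A)\,|A|\,(q/x_c)^{|A|-m}\,\mathbf 1\{A\text{ contains some }B\in\BB\text{ with }|B|=m\}.$$
Now $|A|/m\le1+(|A|-m)$, and $\sum_j(1+j)(q/x_c)^j<\infty$ because $q<x_c$. Hence
\begin{equation}\label{gas}
\PP(\log x_c+\ve,\mu)\le\frac C\ell\sum_{[A]}w(A)\max_{B\subset A,\,B\in\BB}e^{\ve|B|},
\end{equation}
where an empty maximum is $0$.

\emph{Step 3: the activity of the gas.} Let $N_k(A)$ be the number of $k$-tuples of vertices of $A$ with $d_A(z_1,z_i)\le12\ell$ for all $i$. If $B\subset A$ and $B\in\BB$, then $A$ is $\ell$-long and $|B|^k\le d^kN_k(A)$. Since $e^u\le3+2\sum_{k\ge2}u^k/k!$ for $u\ge0$,
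$$\max_{B\subset A,\,B\in\BB}e^{\ve|B|}\le3\cdot\mathbf 1\{A\text{ is }\ell\text{-long}\}+2\sum_{k\ge2}\frac{(d\ve)^k}{k!}N_k(A).$$
Join the points of such a $k$-tuple inside a tree of geodesics from $z_1$. As in \cite{AN}, they are then connected by $2k-3$ edge-disjoint paths, possibly trivial, arranged along one of the at most $2^kk!$ binary trees with $k$ labelled leaves. Each path has length at most $12\ell$. By Lemmas \ref{Lsplit} and \ref{Lcrit},
$$\sum_{[A]}w(A)N_k(A)\le2^kk!\,\beta(12\ell)^{2k-3}\le2^kk!\,(C\ell)^{2k-3}.$$
Take $\ell=\lfloor c\ve^{-1/2}\rfloor$ with $c$ small, so that the series in $k$ is geometric with sum at most $C\ell^{-3}$. The first term also contributes at most $C\ell^{-3}$, by Lemma \ref{Lcrit}. Then \eqref{gas} gives $\PP(\log x_c+\ve,\mu)\le C\ell^{-4}\le C\ve^2$.
\end{proof}

\subsection{Lower bounds for the pressure}

Partition $\Z^d$ into the cells $\Gamma_z=2z+\{0,1\}^d$, $z\in\Z^d$. Let $S(A)$ be the set of $z$ such that $A$ has a vertex in $\Gamma_z$.

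\begin{lemm}\label{Lsurg}
Let $d\ge3$, let $A_0,A_1$ be animals and let $I=S(A_0)\cap S(A_1)$. There are vertex-disjoint animals $A_0',A_1'$ with $S(A_j')=S(A_j)$, such that every edge of $A_j\triangle A_j'$ touches a cell whose index is within distance $1$ of $I$.
\end{lemm}

\begin{proof}
Let $o_j(z)=2z+(j,\dots,j)$. For each $z\in I$, delete from $A_j$ the vertices of $\Gamma_z$ with their edges, and add the vertex $o_j(z)$. Then, for each $z\in I$ and each neighbour $z'$ of $z$ in $S(A_j)$, add the straight path of length $2$ from $o_j(z)$ to $o_j(z')$. If $z'\notin I$, add also all the edges inside $\Gamma_{z'}$.

The resulting graph $A_j'$ visits the same cells as $A_j$. It is connected, since any passage of $A_j$ through a cell $\Gamma_z$ with $z\in I$ can be rerouted through $o_j(z)$. The two graphs can only meet in such cells. There the vertices of $A_0'$ have at most one odd coordinate, and those of $A_1'$ have at most one even coordinate. As $d\ge3$, they are disjoint.
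\end{proof}

\begin{prop}\label{Plower}
Let $d\ge3$ and $\mu>\mu_c$. Then $\PP(\log x_c+\ve,\mu)\ge c\ve^2$ for $\ve\in(0,1]$.
\end{prop}

\begin{proof}
Let $x=x_ce^\ve$; the constants below do not depend on $\ve$. By definition of $x_c$, there are arbitrarily large $k$ with $\sum_{[A]:|A|=k}w(A)\ge e^{\ve k/2}$. Take such a $k$, and put $L=k^2$ and $h=\lfloor\sqrt k\rfloor$. We work in the box formed by the cells with index in $\{0,\dots,L-1\}^d$.

Let $\mathcal U_m$ be the family of animals in this box that visit at most $m$ cells, including all those whose index lies in $h\Z^d$. A grid of straight lines shows that $w(\mathcal U_{m_0})\ge e^{-CL^d/h}$ for some $m_0\le CL^d/h$.

Let $U\in\mathcal U_m$ and let $[A]$ be a class with $|A|=k$. Fix a representative. At least $(L/2)^d$ of its translates by vectors of $2\Z^d$ lie in the box. By averaging, we may choose one of them, still called $A$, such that at most $j:=Ckm/L^d$ elements of $S(A)$ are within distance $1$ of $S(U)$.

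Apply Lemma \ref{Lsurg} to $U$ and $A$, and join $U'$ to $A'$ by a shortest path, which has length at most $Ch$. For large $k$ we obtain an animal $W\in\mathcal U_{m+2k}$. The numbers $|W|$ and $|\partial W|$ differ from $|U|+|A|$ and $|\partial U|+|\partial A|$ by at most $C(j+h)$. Hence $w(W)\ge e^{-C(j+h)}w(U)w(A)$.

Given $W$, there are at most $L^de^{Ch}$ choices for the oriented joining path. It determines $U'$ and $A'$, and so the set $I=S(U')\cap S(A')$, which has at most $j$ elements. This leaves at most $e^{Cj}$ choices for $(U,A)$. Therefore
$$w(\mathcal U_{m+2k})\ge w(\mathcal U_m)\exp\Big(\frac{\ve k}2-C\Big(\frac{km}{L^d}+h+\log L\Big)\Big).$$
For $m\le c\ve L^d$ and $k$ large, the exponent is at least $\ve k/4$. Starting from $m_0$, we can iterate $(c\ve-o(1))L^d/(2k)$ times. The animals in the box thus have total weight at least $\exp((c\ve^2/8-o(1))L^d)$. Let $k\to\infty$ and use \eqref{press}.
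\end{proof}

For $\mu\le\mu_c$ we compare with Bernoulli percolation instead. Let $\theta(r)=\P_r(0\leftrightarrow\infty)$.

\begin{prop}\label{Pperco}
Let $\mu\le\mu_c$ and $r\in[q,1)$, and put $\mathcal I=r\log\frac rq+(1-r)\log\frac{1-r}{1-q}$. If $r\ve\ge\mathcal I$, then
$$\PP(\log q+\ve,\mu)\ge\theta(r)\,(r\ve-\mathcal I).$$
\end{prop}

\begin{proof}
Under $\P_r$, explore the clusters meeting the boundary of $\L_n$, revealing the edges they touch one at a time. Let $H\ge\theta(r)\#\EE_n$ be the mean number of revealed edges. By Wald's identity, $N$ has mean $rH$ and $\partial N$ has mean $(1-r)H$. By (F3) and Jensen's inequality,
$$\log Z_n^{\rm wired}(\log q+\ve,\mu)=\log E_r\Big[\Big(\frac{qe^\ve}r\Big)^N\Big(\frac{1-q}{1-r}\Big)^{\partial N}\Big]\ge H(r\ve-\mathcal I).\qedhere$$
\end{proof}

\section{Proofs of main results}\label{S4}

We first relate the density to the pressure. Let $P\in\G_s(\lambda,\mu)$. By the DLR equations, the mean number of open edges in $\EE_n$ is the average of $\partial_\lambda\log Z_n^{\omega}$ over the boundary configuration $\omega$. By convexity this derivative lies between the left and right difference quotients. The cluster of $\omega$ meets $\L_n$ with probability tending to $1$, so (F1) gives, for every $\ve>0$,
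\begin{equation}\label{dens}
\frac{\PP(\lambda,\mu)-\PP(\lambda-\ve,\mu)}\ve\le\rho(P)\le\frac{\PP(\lambda+\ve,\mu)-\PP(\lambda,\mu)}\ve.
\end{equation}
Every element of $\G_s(\lambda,\mu)$ has a positive density, being stationary and different from the vacuum. Consequently,
\begin{equation}\label{crit}
\PP(\lambda^*(\mu)+\ve,\mu)=o(\ve)\quad\Longrightarrow\quad\G_s(\lambda^*(\mu),\mu)=\emptyset.
\end{equation}

\medskip
{\it Proof of Theorem \ref{T3}.} For $q<x<x_c$ we have $g(x)<\infty$, so $\PP(\log x,\mu)=0$ by Proposition \ref{Pcrude}. For $x>x_c$ the pressure is positive by Proposition \ref{Plower}. Hence $\lambda^*(\mu)=\log x_c$, and the lower bounds follow from Proposition \ref{Plower} and \eqref{dens}. The last assertion follows from Proposition \ref{Pcrude} at $x=x_c$, together with \eqref{crit}. \qed

\medskip
{\it Proof of Theorem \ref{T2}.} For $\mu>\mu_c$, the estimate on the pressure is given by Propositions \ref{Pupper} and \ref{Plower}, since $\lambda^*(\mu)=\log x_c$.

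For $\mu\le\mu_c$ we have $\lambda^*(\mu)=\log q$ by (F3). If $\mu<\mu_c$, Proposition \ref{Pperco} with $r=q$ gives $\PP(\log q+\ve,\mu)\ge q\theta(q)\ve$, and $\theta(q)>0$. The upper bound $\PP(\log q+\ve,\mu)\le\ve$ holds because $N\le\#\EE_n$.

Let $\mu=\mu_c$. In every dimension $\theta(r)\ge c(r-p_c)$ for $r\ge p_c$ \cite{AB}. Take $r=p_c+c'\sqrt\ve$ in Proposition \ref{Pperco}, with $c'$ small enough that $\mathcal I\le r\ve/2$. This gives the lower bound $c\ve^{3/2}$.

For the upper bound, Proposition \ref{Psquare} with $x=q\uparrow p_c$ shows that $\tau^{*3}(0)\le M^{3/8}$ for critical percolation. This is the triangle condition. By the theorem of Barsky and Aizenman \cite{BA}, it implies that $\P_{p_c}$ has no infinite cluster and that $\P_{p_c}(|\CC_0|\ge m)\le C/\sqrt m$. Proposition \ref{Pcrude} with $x=q=p_c$ then gives $\PP(\log p_c+1/m,\mu_c)\le Cm^{-3/2}$, and we conclude by monotonicity in $\lambda$.

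In all three cases, \eqref{dens} at $\lambda=\lambda^*(\mu)+\ve$ gives $\rho(P)\asymp\ve^{\kappa-1}$; for $\ve>1/2$ the upper bound is simply $\rho(P)\le1$. Finally, $\G_s(\lambda^*(\mu),\mu)$ is empty for $\mu\ge\mu_c$ by \eqref{crit}, and non-empty for $\mu<\mu_c$ by (F3). \qed

\medskip
{\it Proof of Theorem \ref{T1}.} Here $\mu=0>\mu_c$. Fitzner and van der Hofstad \cite[Theorem 1.1]{FH} proved that, for $d\ge17$ and $\mu=0$, $|\hat\tau|\le C/(1-\hat D)$ uniformly in $x<x_c$. Integrating gives $g(x_c)<\infty$. So $\G_s(p^*)=\emptyset$ by Theorem \ref{T3}, and $\LL_s(p^*)=\{\delta_0\}$ by (F2).

Let $d\ge d_0$ and $\ve=\log(p/(1-p))-\lambda^*(0)$. If $\ve\le1$, then $\ve\asymp p-p^*$ and Theorem \ref{T2} applies. If $\ve>1$, then $p-p^*\asymp1$, and $\PP(\lambda^*(0)+1,0)\le\rho(P)\le1$ by \eqref{dens} and convexity. \qed

\end{document}
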